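\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{introthm}{Theorem}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{construction}[subsubsection]{Construction}
\newtheorem{setup}[subsubsection]{Setup}
\newtheorem{remark}[subsubsection]{Remark}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}\newcommand{\F}{\mathbb{F}}\newcommand{\PP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}\newcommand{\cF}{\mathcal{F}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\Ss}{\mathscr{S}}\newcommand{\ov}{\overline}
\newcommand{\Sh}{\mathrm{Sh}}\newcommand{\Fl}{\mathrm{Fl}}\newcommand{\Mot}{\mathrm{Mot}}
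\newcommand{\Isog}{\mathrm{Isog}}\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Gal}{\mathrm{Gal}}\newcommand{\Res}{\mathrm{Res}}\newcommand{\Et}{\mathbf{Et}}

\begin{document}
\title[The conjecture of Langlands and Rapoport]{On the conjecture of Langlands and Rapoport for Shimura varieties of arbitrary type at arbitrary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a canonical motive with $G$-structure over $\ov{\F}_p$ to every point of potentially good reduction on a Shimura variety with cuspidal center, and we show that these points are classified by their motives in the manner predicted by Langlands and Rapoport. The Shimura datum may be of exceptional type, and the prime $p$ is arbitrary: the group may be ramified at $p$, and need not be quasi-split there. It follows that every limpid integral canonical model, in the sense of Madapusi--Youcis, satisfies the Langlands--Rapoport conjecture, with no twist and with a functorial bijection. We also obtain Tate's theorem for every isogeny class and, at quasi-split primes, CM lifts. The geometric ingredient is a Rapoport--Zink uniformization theorem for all these Shimura varieties, proved entirely in the generic fiber.
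\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Langlands and Rapoport~\cite{LR} conjectured that the points of a Shimura variety modulo $p$ are classified by motives with additional structure. This article proves a form of their conjecture for Shimura data of all types, including $E_6$, $E_7$ and mixed $D_n$, and at all primes. Our starting point is the work of Madapusi--Youcis~\cite{MY}, which shows that an integral canonical model is controlled by the $p$-adic local system on its generic fiber, and that Weil restriction can stand in for a moduli interpretation. We apply both principles directly to the generic fiber. In this way we also reach the primes at which no integral model is known.

\subsection{Motivic points and the main theorem}

\begin{setup}\label{setup}
Fix a prime $p$ and embeddings $\mathbb{C}\supset\ov\Q\subset\ov\Q_p$. Let $C$ be the completion of $\ov\Q_p$, let $L\subset C$ be the algebraic closure of $\breve\Q_p$, and let $\F$ be their residue field. \emph{All Shimura data $(G,X)$ are assumed to have cuspidal center}: $Z(G)^\circ$ has the same split rank over $\Q$ and over $\R$. This is the condition $G=G^c$ of~\cite{MY}; it holds for adjoint data and for data of Hodge type. Write $\Sh=\varprojlim_K\Sh_K$ for the Shimura variety, $E$ for the reflex field, and $E_v$ for its completion. Let $\mu$ be the class of the inverse of the Shimura cocharacter, so that $\mu$ splits the Hodge filtration.
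\end{setup}

\begin{definition}[Good points]
For $x\in\Sh(L)$, the equation $\sigma x=x\rho_x(\sigma)$ defines a homomorphism $\rho_x=(\rho_{x,\ell})_\ell$ from an open subgroup of $\Gal(L/\breve\Q_p)$ to $G(\A_f)$. We call $x$ \textbf{potentially crystalline} if $\rho_{x,p}$ is so. We call $x$ \textbf{good} if, in addition, $\rho_{x,\ell}$ has finite image for each $\ell\ne p$.
\end{definition}

\begin{remark}[Motives over $\F$]
The Hodge conjecture for CM abelian varieties was recently proved in~\cite{OAI}; see also~\cite{Mi26}. By work of Milne, the motives of abelian varieties over $\F$ therefore form a Tannakian category $\Mot$ with the properties that Langlands and Rapoport anticipated. We recall these in Theorem~\ref{thm:milne}. A \textbf{$G$-motive} is an exact tensor functor $M\colon\mathrm{Rep}_\Q(G)\to\Mot$. It has an automorphism group $I_M$ over $\Q$, an \'etale realization $\omega^pM$ over $\A_f^p$, a $G$-isocrystal $b_M$, and an archimedean realization $\omega_\infty M$.

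A special point $x\in\Sh$ has a CM motive with $G$-structure. Its reduction is a $G$-motive $M_x$ equipped with a trivialization $\eta_x$ of $\omega^pM_x$. We call the $G$-motives so obtained \textbf{special}. The isomorphism class of $\omega_\infty M_x$ depends only on $X$, and we say that $M$ is \textbf{of type $X$} if $\omega_\infty M$ lies in this class.
\end{remark}

\begin{definition}[Motivic points]
A \textbf{motivic point} of $(G,X)$ is an isomorphism class of triples $(M,\eta,m)$, where:
\begin{enumerate}
\item $M$ is a $G$-motive of type $X$ with $[b_M]\in B(G,\mu)$;
\item $\eta$ is a trivialization of $\omega^pM$;
\item $m$ is an $L$-point of the local Shimura variety $\cM_{b_M}$ at infinite level.
\end{enumerate}
The group $G(\A_f)$ acts through $(m,\eta)$, and the Weil group $W_{E_v}$ acts by transport of structure.
\end{definition}

\begin{introthm}[Classification of good points, \S\ref{sub:main}]\label{A}
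There is a canonical injection $x\mapsto(M_x,\eta_x,m_x)$ from the good points of $\Sh(L)$ to the motivic points of $(G,X)$. It is functorial in the Shimura datum, it is equivariant for $G(\A_f)\times W_{E_v}$, and at special points it is given by reduction of CM motives. Whether $(M,\eta,m)$ lies in its image depends only on $M$, and the inverse map is \'etale analytic in $m$ at every neat level. Moreover:
\begin{enumerate}
\item If $\ker^1(\Q,G)=1$, for instance if $G$ is adjoint, then the map is bijective.
\item If $G^{\mathrm{der}}$ is simply connected, then $M$ occurs if and only if the induced $G^{\mathrm{ab}}$-motive is special.
\item If $G_{\Q_p}$ is quasi-split, then $M$ occurs if and only if it is special.
\end{enumerate}
\end{introthm}

In other words,
\[
\Sh(L)^{\mathrm{good}}=\bigsqcup_M I_M(\Q)\backslash\bigl(\cM_{b_M}(L)\times G(\A_f^p)\bigr).
\]
Case (2) is the setting of~\cite{LR}, and there the conditions on $M$ are exactly their conditions of admissibility.

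\subsection{Applications}

Recall that an integral canonical model (ICM) in the sense of~\cite{MY} is \emph{limpid} if the $\ell$-adic local systems extend over it for all $\ell\ne p$.

\begin{introthm}[The Langlands--Rapoport conjecture, \S\ref{sub:LR}]\label{B}
Suppose that $K_p$ is hyperspecial and that $\Sh_{K_pK^p}$ has a limpid ICM at $v$ for small $K^p$. Let $\Ss_{K_p}$ be the limit of these models. Then there is a canonical bijection
\[
\Ss_{K_p}(\F)\simeq\bigsqcup_{[\phi]}I_\phi(\Q)\backslash\bigl(X_p(\phi)\times X^p(\phi)\bigr),
\]
where $[\phi]$ runs over the conjugacy classes of admissible morphisms. It is compatible with Frobenius, with $Z(G)(\Q_p)\times G(\A_f^p)$, and with maps of unramified Shimura data.
\end{introthm}

By~\cite{MY}, such models exist at all hyperspecial primes for data of abelian type, at all odd ones for data of pre-abelian type, and at all large primes in general.

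\begin{introthm}[Tate's theorem and CM lifts, \S\ref{sub:LR}]\label{C}
Let $x$ be a good point. Its self-isogenies, in the sense of Definition~\ref{def:isog}, are the rational points of the connected reductive group $I_{M_x}$. This group has the same rank as $G$, and in every realization it is the centralizer of a sufficiently divisible power of the Frobenius of $M_x$. If $G_{\Q_p}$ is quasi-split, then $x$ is isogenous to a special point.
\end{introthm}

\subsection{Comparison with existing results}

\begin{remark}[Abelian type]
For data of abelian type and hyperspecial level, Kisin~\cite{Kis} proved the conjecture up to a twist in the action of $I_\phi(\Q)$. Kisin--Shin--Zhu~\cite{KSZ} controlled this twist well enough to count points. Langlands and Rapoport had treated certain PEL cases under hypotheses that are now theorems, and Milne has asked for a proof along their motivic lines for all data of abelian type; see~\cite[3.13--3.14]{Mi26}.
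\end{remark}

\begin{remark}[Exceptional type]
For large $p$, Bakker--Shankar--Tsimerman~\cite{BST} construct integral models and CM lifts of $\mu$-ordinary points. Madapusi--Youcis~\cite[\S7.4]{MY} prove Tate's theorem at the $\mu$-ordinary points of a limpid ICM. They also announce work of Lee--Madapusi that deduces uniformization, CM lifts and point counting formulas from the existence of such a model. Theorems~\ref{A} and~\ref{C} assume no model and exclude no prime. They also identify the motive of each individual point, which is more than a count of points requires.
\end{remark}

\begin{remark}[What is not proved]
We do not construct integral models. At a prime where none is available, Theorem~\ref{A} is our substitute for the statement about $\F$-points. We do not treat centers that are not cuspidal. Theorems~\ref{A}--\ref{C} depend on the preprint~\cite{OAI}; Theorem~\ref{D} below does not.
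\end{remark}

\subsection{Uniformization}

By Fontaine's theory, a potentially crystalline point $x$ determines a $G$-isocrystal $b_x$ and a point $m_x\in\cM_{b_x}(L)$. The next result is what allows us to speak of isogenies.

\begin{introthm}[Uniformization, Theorem~\ref{thm:unif}]\label{D}
For every potentially crystalline $x\in\Sh(L)$, there is a unique $G(\Q_p)$-equivariant map $\theta_x\colon\cM_{b_x,C}\to\Sh_C$ that carries $m_x$ to $x$ and is defined, modulo each $K^p$, over a finite extension of $\breve\Q_p$.
\end{introthm}

For data of abelian type, statements of this kind go back to Rapoport--Zink~\cite{RZ}; see~\cite{PR,DHKZ,ShW}, and~\cite{Kim} for their relation to Igusa stacks. We first show that the basic locus is a covering of a period domain, and that this covering splits after Weil restriction. The use of rational curves here is modeled on Koll\'ar's~\cite{Kol}. A maximum principle for the Hodge--Tate period map then carries the result to the other Newton strata. It rests on Scholze's method~\cite{Sch15} of reducing Hodge--Tate periods modulo $p$.

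To compare isogenies with isomorphisms of motives, we enlarge a totally real field until both can be assembled from Shimura subvarieties of type $A_1$. This device is due to Piatetski-Shapiro and Borovoi~\cite{Bor}, who used it to study canonical models. Finally, special points are produced by a variant of the arguments of Tate and Kisin~\cite{Kis}.

\subsection{Notation and conventions}

\begin{itemize}
\item Levels $K=K_pK^p$ are neat, $\Et_{K,\ell}$ is the $\ell$-adic local system on $\Sh_K$, and $d=\dim X$.
\item The letter $F$ always denotes a totally real number field.
\item Analytic spaces at infinite level are diamonds, as in~\cite{ECD,SW}.
\item A semisimple element is \emph{strongly regular} if its centralizer is a torus.
\end{itemize}

\section{Period maps}

\subsection{Local Shimura varieties}

\begin{remark}[Modifications]\label{rem:local}
We follow~\cite{SW}. Let $\Fl$ be the flag variety that classifies the modifications $\cE$ of type $\mu$ of the trivial $G$-bundle on the Fargues--Fontaine curve. The modifications of $\cE$ of the inverse type correspond to filtrations of type $\mu$ on its fiber $\cE_\infty$. The filtration that gives back the trivial bundle is the Hodge filtration.

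Let $b$ be a $G$-isocrystal with class in $B(G,\mu)$. Write $\cE_b$ for its bundle, $J_b$ for its automorphism group, and $\cF_b$ for the variety of filtrations of type $\mu$ on $\cE_{b,\infty}$. The space $\cM_b$ classifies points of $\Fl$ together with an isomorphism $\cE\simeq\cE_b$, so that we have maps
\[
\Fl\longleftarrow\cM_b\longrightarrow\cF_b .
\]
The second is a $G(\Q_p)$-torsor over an open subspace $\cF_b^a$, which is geometrically connected~\cite{GL}. The quotient $\cM_{b,K_p}$ is a partially proper rigid space, \'etale over $\cF_b^a$, and each of its geometric connected components surjects onto $\cF_{b,C}^a$. If $b$ is basic, then the first map is a $J_b(\Q_p)$-torsor over the \textbf{basic locus}, which is open in $\Fl$.

A point $m\in\cM_b(L)=\varprojlim\cM_{b,K_p}(L)$ defines the germ $\rho_m$ of a crystalline representation of type $\mu$ with values in $G(\Q_p)$. Every such germ comes from a pair $(b,m)$, which is unique up to unique isomorphism. For the germ $\rho_{x,p}$, this pair is $(b_x,m_x)$.
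\end{remark}

\begin{definition}
Let $T\subset J_b$ be a maximal torus. A cocharacter $\lambda\in X_*(T)$ is \textbf{admissible} if it lies in the class $\mu$ and its Galois average is the Newton cocharacter $\nu_b$.
\end{definition}

\begin{lemma}\label{lem:adm}
The filtration split by an admissible $\lambda$ is a point of $\cF_b^a(L)$ fixed by $T$.
\end{lemma}
\begin{proof}
In any representation, the Harder--Narasimhan filtration of the filtered isocrystal is $T$-stable. The weights $\chi$ of $T$ on a $T$-stable subisocrystal form a Galois-stable multiset, so $\sum\langle\chi,\lambda\rangle=\sum\langle\chi,\nu_b\rangle$. The filtration is thus weakly admissible, and for $L$-points this suffices.
\end{proof}

\subsection{Shimura varieties}

\begin{remark}[Frames]
By~\cite{DLLZ}, $\Et_{K,p}$ is de Rham, and is associated with the usual filtered de Rham $G$-torsor on $\Sh_K$. A \textbf{frame} at $y\in\Sh_K(C)$ is a trivialization of this torsor at $y$. It extends horizontally over the formal neighborhood of $y$. Since the Kodaira--Spencer map is an isomorphism, the Hodge filtration then identifies this neighborhood with a formal neighborhood in the variety $\cF$ of filtrations of type $\mu$. We call this identification the \textbf{formal period map}.
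\end{remark}

\begin{lemma}[Rigidity]\label{lem:rigid}
Let $U$ be a smooth, geometrically connected rigid space over a finite extension of $\breve E_v$. Let $f,f'\colon U\to\Sh_K$ agree at $u\in U(L)$, and suppose that there is an isomorphism $f^*\Et_{K,p}\simeq f'^*\Et_{K,p}$ that is the identity at $u$. Then $f=f'$.
\end{lemma}
\begin{proof}
The isomorphism identifies the filtered torsors with connection. So $f$ and $f'$ have the same composite with the formal period map, and hence the same formal germ at $u$.
\end{proof}

\begin{remark}[The boundary and the Hodge--Tate period map]\label{rem:HT}
Let $\ov S_K$ be a smooth projective toroidal compactification of $\Sh_K$. Let $\ov S_\infty$ be the limit of its normalizations in the covers $\Sh_{K_p'K^p}$. We use the following facts.
\begin{enumerate}
\item At a boundary point, the local monodromies of $\Et_{K,\ell}$ along the branches of the boundary are commuting unipotent elements with linearly independent logarithms. This includes $\ell=p$.
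\item The bundle $\omega=\Omega^d_{\ov S_K}(\log)$ is semiample, and defines the Baily--Borel compactification $S_K^*$.
\item There is a $K_p$-equivariant map $\pi\colon\ov S_\infty\to\Fl$, which is $G(\Q_p)$-equivariant on the interior. The filtered torsor $\pi^*\cE_\infty$ is $K_p$-equivariantly isomorphic to the pullback of the canonical extension of the de Rham torsor. In particular, over $C$, we have $\omega\simeq\pi^*\cL$, where $\cL$ is the anticanonical bundle of $\Fl$.
\end{enumerate}
For (3), see~\cite[\S4]{RC}. The $B_{\mathrm{dR}}^+$-lattice that defines $\cE$ is the lattice of horizontal sections in the logarithmic comparison isomorphism of~\cite{DLLZ}.

Both $\omega$ and the canonical bundle of $\cM_{b,K_p}$ are obtained from the filtered torsor $\cE_\infty$ by the same character. A continuous $K_p$-invariant metric on $\cL$ therefore induces continuous metrics on both. We call these the \textbf{Hodge--Tate metrics}.
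\end{remark}

\begin{lemma}\label{lem:bdry}
The map $\pi$ carries the boundary of $\ov S_\infty$ into the complement of the basic locus.
\end{lemma}
\begin{proof}
A geometric boundary point $y$ is fixed by a local monodromy element $1\ne u\in K_p$. This gives a non-trivial automorphism of $\cE_{\pi(y)}$. By Remark~\ref{rem:HT}(3), it acts trivially on the fiber at $\infty$. But for basic $b$, the group $\mathrm{Aut}(\cE_b)=J_b(\Q_p)$ acts faithfully on that fiber.
\end{proof}

\subsection{Weil restriction}

\begin{construction}
Let $G\to A$ be the largest quotient of $G$ that is a $\Q$-split torus; its kernel is connected. Set
\[
G_F=\Res_{F/\Q}(G\otimes F)\times_{\Res_{F/\Q}(A\otimes F)}A ,
\]
and let $X_F$ be the conjugacy class containing the diagonal. This is a variant of the modified Weil restriction of~\cite[\S7.6]{MY}. It is a Shimura datum with cuspidal center and reflex field $E$, functorial in $(G,X)$ and in $F$. The map $\Sh(G)\to\Sh(G_F)$ is injective, and we write it as $x\mapsto x_F$. We use the notation $H_F$ also for maximal tori and for inner forms of connected subgroups of full rank, all of which map onto $A$ with connected kernel.

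The group $(G_F)_{F'}$ maps to $G_{FF'}$, compatibly with the embeddings of $G_F$. So repeating the construction amounts, for our purposes, to enlarging $F$.
\end{construction}

\begin{remark}[Totally real points]\label{rem:MB}
Let $V$ be a smooth, geometrically irreducible variety over $F$, and let $\Omega_\tau\subset V(\R)$ be a non-empty open set for each real place $\tau$. By~\cite[Th\'eor\`eme 1.3]{MB}, $V$ has a point over a totally real extension all of whose conjugates lie in the $\Omega_\tau$.

Consequently, an $H_F$-torsor with a real point becomes trivial after enlarging $F$. Indeed, the induced $A$-torsor has a rational point in the image of the real points, and the fiber over this point is the Weil restriction of a variety $V$ as above.
\end{remark}

\begin{lemma}\label{lem:admF}
Let $T\subset J_b$ be a maximal torus. For a suitable $F$, the torus $T_F$ has an admissible cocharacter.
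\end{lemma}
\begin{proof}
Choose $F$ such that all its completions at $p$ are isomorphic to one Galois extension $k/\Q_p$, of degree $n$, that splits $T$. We need cocharacters $\lambda_\tau\in X_*(T)$ in the class $\mu$, indexed by $\tau\in\Gal(k/\Q_p)$, with $\frac1n\sum\tau^{-1}\lambda_\tau=\nu_b$. Let $\ov\mu$ be the average of the dominant representatives of the Galois conjugates of $\mu$. Since $[b]\in B(G,\mu)$, the cocharacter $\nu_b$ is a convex combination, with rational coefficients, of Weyl conjugates of $\ov\mu$. So the $\lambda_\tau$ exist when $n$ is sufficiently divisible.
\end{proof}

\section{Uniformization of the basic locus}

In this section, $b$ is basic and $J=J_b(\Q_p)$.

\subsection{Coverings of period domains}

\begin{definition}
A map $Y\to U$ to a rigid space is a \textbf{profinite covering} if, over each quasi-compact open subspace of $U$, it is a cofiltered limit of finite \'etale covers.
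\end{definition}

\begin{theorem}\label{thm:sc}
Suppose that $G^{\mathrm{ad}}_{\Q_p}$ is a product of Weil restrictions of split groups. Then every $C$-point of a profinite covering $Y\to\cF^a_{b,C}$ lies on a section.
\end{theorem}

Let $C'\supset C$ be complete and algebraically closed. For a rank one point $z$ over $C'$, let $\delta(z)$ be its residual transcendence degree plus the rational rank of its value group modulo $|C'^\times|$. This invariant is additive in towers, and is at most $n$ on a space of dimension $n$.

\begin{lemma}\label{lem:codim}
Under the hypothesis of the theorem, every $z\in\cF_{b,C'}\setminus\cF^a_{b,C'}$ satisfies $\delta(z)\leqslant d-2$.
\end{lemma}
\begin{proof}
The modification of $\cE_b$ at $z$ is some $\cE_{b'}$, where $b'$ is not basic and has trivial Kottwitz invariant. We have $\delta(z)\leqslant d-\langle2\rho,\nu_{b'}\rangle$ by the usual dimension count for Newton strata~\cite[\S4.2]{CS}, \cite[\S5]{CFS}. Namely, the space of modifications from $\cE_b$ to $\cE_{b'}$ is a $J$-torsor over an open subspace of a flag variety of dimension $d$, so $\delta\leqslant d$ on it. Its fiber over $z$ is a torsor under $\mathrm{Aut}(\cE_{b'})$, whose identity component is an iterated extension of Banach--Colmez spaces of total dimension $\langle2\rho,\nu_{b'}\rangle$.

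To see that $\langle2\rho,\nu_{b'}\rangle\geqslant2$, we may by Shapiro's lemma work with a split group over a finite extension of $\Q_p$. Then $b'$ is basic in the Levi factor of a proper standard parabolic subgroup. Let $2\rho_N$ be the sum of the roots in its unipotent radical. The Kottwitz invariant of $b'$ in the Levi factor is a sum $\sum n_\alpha\alpha^\vee$ over the simple coroots outside that factor. The integers $n_\alpha$ are non-negative and not all zero, because $\nu_{b'}$ is dominant and not central. Since $\langle2\rho_N,\alpha^\vee\rangle\geqslant2$ for these coroots, we get $\langle2\rho,\nu_{b'}\rangle=\sum n_\alpha\langle2\rho_N,\alpha^\vee\rangle\geqslant2$.
\end{proof}

\begin{lemma}\label{lem:conn}
Let $V$ be an irreducible variety over $L$. An open subset of the Berkovich space of $V_C$ that contains all points with $\delta=\dim V$ is connected.
\end{lemma}
\begin{proof}
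Divisorial points are dense, so it is enough to join two of them. By~\cite{dJ}, they are the images of two vertices in the skeleton of a semistable model of a geometrically connected alteration of a compactification of $V$. This skeleton is connected, and all its points have $\delta=\dim V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sc}]
Consider the smooth variety of maps $c\colon\PP^1\to\cF_b$ with $H^1(\PP^1,c^*T_{\cF_b}(-3))=0$. It is non-empty because $\cF_b$ is rationally connected. Let $\mathcal R$ be an irreducible component. Evaluation at any three distinct points is a smooth map on $\mathcal R$.

Fix $m_0\in\cF_b^a(L)$, and let $O\subset\cF_b$ be the open orbit of its stabilizer. For $m\in O$, let $\mathcal R_m\subset\mathcal R$ be defined by $c(0)=m_0$ and $c(\infty)=m$. It is non-empty and irreducible, since $\mathcal R$ is irreducible and $G$-stable, and $(m_0,m)$ has an open $G$-orbit and a connected stabilizer.

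Let $W$ be the open subspace of those $c$ with $c(0)=m_0$ and $c(\infty)\in O$ whose image lies in $\cF_b^a$. Take $m\in(O\cap\cF_b^a)(C')$. The evaluation map $\mathcal R_m\times\mathbb G_m\to\cF_b$ is smooth of relative dimension $\dim\mathcal R_m+1-d$. So, if $c\in\mathcal R_m$ has $\delta(c)=\dim\mathcal R_m$, then every point in the image of $\{c\}\times\mathbb G_m$ has $\delta\geqslant d-1$. By Lemma~\ref{lem:codim}, $c$ lies in $W$. Therefore evaluation at $\infty$ is a smooth surjection $W\to O\cap\cF_b^a$. By Lemma~\ref{lem:conn}, its fibers over $L$-points are connected.

Finite \'etale covers of a projective line over an affinoid come from the affinoid. So, for $z_0\in Y(C)$ above $m_0$, the map $W\times\PP^1\to\cF_b^a$ has a unique lift to $Y$ that equals $z_0$ along $W\times\{0\}$. Its restriction to $W\times\{\infty\}$ is constant on the fibers of $W$ over $L$-points, since $Y$ has profinite fibers. Its two pullbacks to $W\times_{\cF_b}W$ thus agree at all $L$-points, and hence everywhere, as one sees on each finite layer. So it descends to a section of $Y$ over $O\cap\cF_b^a$. This extends over $\cF_b^a$ by normality. It passes through $z_0$, because on each curve in $W$ it agrees with the given lift.

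Thus every point above $m_0$ lies on a section. The same follows for every $C$-point, since $\cF^a_{b,C}$ is connected.
\end{proof}

\subsection{The basic locus as a covering}

\begin{construction}
Set $\widetilde Y=(\Sh/K^p)\times_{\Fl}\cM_b$ and $Y=\widetilde Y/G(\Q_p)$. We have a $J$-equivariant map $u\colon Y\to\cF_b^a$. It is proper: by Lemma~\ref{lem:bdry}, the map $\widetilde Y\to\cM_b$ is a base change of $\pi\colon\ov S_\infty\to\Fl$. The quotient $\widetilde Y/K_p$ is \'etale over $Y$, and is a $J$-torsor over an open subspace of $\Sh_K$. On it, the de Rham torsor has a \textbf{tautological frame}, given by $\cE_\infty\simeq\cE_{b,\infty}$. The map $u$ records the Hodge filtration in this frame.
\end{construction}

\begin{proposition}\label{prop:cover}
The map $u$ is a profinite covering. The tautological frame is horizontal along any local section of $u$.
\end{proposition}
\begin{proof}
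\emph{Step 1: charts.} Let $J_0\subset J$ be compact, open and torsion-free. The rigid space $\widetilde Y/(K_p\times J_0)$ is \'etale over $\Sh_K$. By~\cite{Ha}, it has an \'etale cover by affinoids $U=\mathrm{Spa}\,R[1/p]$, with $R$ strictly semistable over the integers of a finite extension of $\breve E_v$. Let $\widetilde U\to U$ be the induced $J_0$-torsor. Fix a smooth model of the flag variety $\cF_b$, which we use to measure the radii of balls. After shrinking $J_0$ and $U$, we may assume that $u(\widetilde U)$ lies in the unit polydisc of a big cell of this model. We may also assume that $R$ has commuting derivations $\partial_1,\dots,\partial_d$ that span the tangent bundle of $U$. The \'etale maps $\widetilde U\to Y$ so obtained cover $Y$.

Let $V$ be a faithful representation of $J_b$. Over $\breve\Q_p$, it is also a representation of $G$. It defines a $\Q_p$-local system $\mathbb V$ on $U$, and $\mathbb V\otimes\mathbb B^+_{\mathrm{dR}}$ is the completion of $\cE(V)$ at $\infty$. The comparison isomorphism therefore gives a horizontal isomorphism
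\[
\mathbb V\otimes\mathcal O\mathbb B^+_{\mathrm{dR}}\simeq V_{\mathrm{dR}}\otimes\mathcal O\mathbb B^+_{\mathrm{dR}}. \tag{$*$}
\]
In particular, $\mathbb V$ is $\mathbb C_p$-admissible at each generic point of the special fiber of $R$. By Sen's theorem for imperfect residue fields~\cite[Theorem 2.1]{Oh}, inertia there has finite, and hence trivial, image in $J_0$. Since $R$ is regular, purity shows that $\widetilde U$ is the generic fiber of the completion $R_\infty$ of a union of finite \'etale Galois $R$-algebras $R_n$. Write $U_n=\widetilde U/J_n$ for the corresponding covers.

The $\partial_i$ extend continuously to $R_\infty$ and commute with $J_0$. Being formally \'etale over $R$, the ring $R_\infty$ maps to $\mathcal O\mathbb B^+_{\mathrm{dR}}$ compatibly with connections. So $(*)$ identifies $V_{\mathrm{dR}}$ with $(V\otimes R_\infty)^{J_0}$, as a module with connection. This says that the tautological frame is defined over $R_\infty[1/p]$ and is horizontal. Thus $u$ is given by a tuple in $R_\infty^d$, and its Jacobian matrix $(\partial_iu_j)$ is the Kodaira--Spencer map, which is invertible over $R_\infty[1/p]$.

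\emph{Step 2: plaques.} Let $B$ be a $p$-complete flat $\Z_p$-algebra. For a point $y\colon R_\infty\to B$ and $a\in(p^2B)^d$, let $y+a$ be the point $f\mapsto\sum_Iy(\partial^If)a^I/I!$. By Newton's method, there is a constant $e$ with the following property for all large $N$, uniformly in $y$. Every tuple congruent to $u(y)$ modulo $p^{N+e}$ equals $u(y+a)$ for a unique $a\equiv0\bmod p^N$. So, through every geometric point of $\widetilde U$, there passes a section of $u$ over a ball of a fixed radius. We call it a \emph{plaque}. The frame is horizontal along it.

Choose $u'\in R_n^d$ very close to $u$. It defines an \'etale map on $U_n$, and has the same property with the same $e$. Applying this property to $y=\mathrm{id}$, we find an automorphism $\alpha(y)=y+a(y)$ of $\widetilde U$ with $u=u'\circ\alpha$. Hence $u|_{\widetilde U}$ is a limit of separated \'etale maps. It follows that two sections of $Y\to\cF_b$ over a connected rigid space coincide once they agree at a point. So the plaques in $Y$ do not depend on the chart, and every section agrees with a plaque near each geometric point. This proves the second assertion.

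\emph{Step 3: a second action.} For $j\in J_n$, set $j*y=\alpha^{-1}j\alpha(y)$. This action makes $\widetilde U$ a $J_n$-torsor over $U_n$, compatibly with the maps $u$ and $u'$. We have $j*y=jy+a'$ for some small $a'$. So $j*y$ has an intrinsic description: it is the point above $u(y)$ on the plaque through $jy$.

Let $D\subset\cF_b^a$ be a quasi-compact open subspace, and cover $Y_D$ by finitely many charts. For a small compact open subgroup $J_D$, the actions $*$ descend to an action of $J_D$ on $Y_D$ over $D$. After shrinking $J_D$, this action is free. Indeed, the complement of the diagonal in $\widetilde U\times_Y\widetilde U$ is closed and quasi-compact, so it contains no pair $(y,j*y)$ with $j$ close to $1$.

The quotient $Y_D/J_D$ is proper over $D$. It has an \'etale cover by the quotients of the charts, and these are \'etale over $D$. So it is \'etale over $D$~\cite[Proposition 11.30]{ECD}, and hence finite \'etale. Letting $J_D$ shrink exhibits $Y_D$ as a limit of finite \'etale covers.
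\end{proof}

\begin{theorem}[Basic uniformization]\label{thm:basic}
Suppose that $y\in\Sh(C)$ and $m\in\cM_b(C)$ have the same image in $\Fl$. Then there is a $G(\Q_p)$-equivariant map $\theta\colon\cM_{b,C}\to\Sh_C$ over $\Fl$ with $\theta(m)=y$, along which the tautological frame is horizontal.
\end{theorem}
\begin{proof}
The limit $Y(G)$ of the spaces $Y$ over all $K^p$ is a profinite covering of $\cF_{b,C}^a$. We need a section of it through $(y,m)$. Choose $F$ such that $G$ splits over all its completions at $p$. Then $Y(G)$ injects into the pullback of $Y(G_F)$. By Theorem~\ref{thm:sc}, the latter has trivial monodromy over every connected quasi-compact open subspace. So the same holds for $Y(G)$.
\end{proof}

\section{Uniformization in general and isogenies}

\subsection{A maximum principle}

\begin{proposition}\label{prop:max}
Let $\mathfrak{Fl}$ be a model of $\Fl$ as a flag scheme over the integers of a finite extension of $E_v$, and let $B\subset\Fl_C$ be the tube of a big cell. Let $T\to B$ be a torsor under a profinite group. Then, for every function $a$ on $Z=T\times_{\Fl}\ov S_\infty$, the maximum of $|a|$ is attained at a $C$-point lying over the basic locus.
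\end{proposition}
\begin{proof}
By Ax's theorem~\cite{Ax}, an element of a completed algebraic closure that is Galois invariant modulo $p^3$ is congruent modulo $p$ to an element of the ground field. Applied to residue fields, this shows that functions on our towers can be approximated locally by functions of finite level. In particular, if $a\ne0$, we can scale it so that $\max|a|=1$.

Modulo $p^3$, the function $a$ is fixed by an open subgroup of the profinite group. Form $\prod_\sigma(t-\sigma a)$ over a set of coset representatives. Its coefficients are invariant modulo $p^3$. At any point, one of the non-leading coefficients is a unit if and only if one of the $\sigma a$ is. Replacing $a$ by a suitable coefficient, we may therefore assume that, locally on $\pi^{-1}(B)$, it is congruent to a function of finite level modulo topologically nilpotent elements.

Let $s_0,\dots,s_r$ be a basis of $H^0(\mathfrak{Fl},\cL)$. By quasi-compactness, there is a single finite level $\ov S$ at which $a$ and the sections $\pi^*s_i$ of $\omega$ have such approximations on a finite cover. Choose a normal projective model $\mathfrak X$ of $\ov S$, over the integers of a finite extension, to which this cover and these approximations extend. Write $X_0$ for its reduced geometric special fiber. The approximations to the $s_i$ generate a line bundle $\mathfrak w$ that extends $\omega$. They also define a map $\ov\pi\colon X_0\to\mathfrak{Fl}_\F$ with $\ov\pi^*\cL\simeq\mathfrak w|_{X_0}$. The function $a$ reduces to a non-zero regular function $\ov a$ on the preimage of the big cell.

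The bundle $\mathfrak w$ is semiample on the generic fiber. It is semiample on $X_0$, and hence on the whole special fiber, as the latter has characteristic $p$. By Witaszek's theorem~\cite{Wi}, a line bundle on $\mathfrak X$ with these two properties is semiample. Let $c\colon\mathfrak X\to\mathfrak X'$ be the associated contraction. Its fibers in $X_0$ are proper and connected, and $\ov\pi$ contracts them. So $\ov a$ is constant on each fiber on which it is defined.

The special fiber of $\mathfrak X'$ has pure dimension $d$. So every fiber of $c$ in $X_0$ meets a component $X_1\subset X_0$ on which $c$ is generically finite. On such a component $\mathfrak w$ is big, so that $X_1$ surjects onto $\mathfrak{Fl}_\F$. Thus $\ov a$ is non-zero on a component that surjects onto $\mathfrak{Fl}_\F$.

Finally, the Gauss point of $B$ is basic, since the other Newton strata have dimension less than $d$~\cite[\S4.2]{CS}, \cite[\S5]{CFS}. The basic locus is open, so it contains the tube of a dense open subset of the big cell. We can take any $C$-point that reduces to a point of $X_1$ above this subset at which $\ov a\ne0$.
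\end{proof}

\subsection{Existence of uniformizations}

\begin{definition}
Let $[b]\in B(G,\mu)$ be arbitrary. A \textbf{uniformization} is a $G(\Q_p)$-equivariant map $\theta\colon\cM_{b,C}\to\Sh_C$ whose composite with each projection to $\Sh/K^p$ is defined over a finite extension of $\breve\Q_p$.
\end{definition}

A uniformization identifies the $p$-adic local systems, and so also the filtered de Rham torsors. Hence it is \'etale at finite level, and $\rho_{\theta(m),p}=\rho_m$ for all $m\in\cM_b(L)$.

\begin{theorem}\label{thm:unif}
For every potentially crystalline $x\in\Sh(L)$, there is a unique uniformization $\theta_x\colon\cM_{b_x,C}\to\Sh_C$ with $\theta_x(m_x)=x$.
\end{theorem}
\begin{proof}
Write $b=b_x$ and $m=m_x$, identify $\cF_b$ with $\cF$, and let $o\in\cF$ be the image of $m$. Fix $K$. We call the images of the points $mg$ in $\cM_{b,K_p}$, for $g\in G(\Q_p)$, the \emph{base points}. They make up the fiber over $o$, and so meet every geometric component. Uniqueness therefore follows from Lemma~\ref{lem:rigid}.

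Crystalline comparison gives a frame at $x$, and hence at each $xg$. The formal period maps now prescribe a formal germ $\widehat\theta$, from $mg$ to $xg$, at every base point. We must show that these germs come from a map $\cM_{b,K_p}\to\Sh_K$. Such maps are determined by their germs, so they will be compatible with changes of level and with $G(\Q_p)$. Since $\rho_m=\rho_{x,p}$, they will also be defined over a finite extension that depends only on $K^p$.

\emph{Step 1: deforming a bounded part of $\cM_b$.} Let $D\subset\cM_{b,K_p}$ be a quasi-compact open subspace, and let $mg_1,\dots,mg_s$ be the base points in it. Set $\xi=\pi(x)$; this is also the image of $m$ in $\Fl$. Choose coordinates on a big cell of $\Fl$ that are units at $\xi$. Extracting their $p$-power roots gives a perfectoid cover, on which we choose a $C$-point $t_0$ above $\xi$. This point has a basis of affinoid perfectoid neighborhoods $T$, each of which is a torsor under a profinite group over a small polydisc $B\ni\xi$. Homotheties and translations of the big cell are induced by $G$, so each $B$ is as in Proposition~\ref{prop:max}.

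For small $T$, the identification $\cE_\infty\simeq\cE_{b,\infty}$ at $t_0$ extends to a trivialization of $\cE_\infty$ over $T$ that carries the Hodge filtration to $o$. The modifications of $\cE$ of the inverse type are then parameterized by $T\times\cF$. Let $\mathcal N\to T\times\cF$ classify the trivializations of the modified bundle modulo $K_p$. This map is \'etale~\cite[\S22.6]{SW}, and the fiber of $\mathcal N$ over $t_0$ is $\cM_{b,K_p,C}$. By~\cite[Proposition 11.23]{ECD}, after shrinking $T$, the inclusion of $D$ extends to a map $T\times D\to\mathcal N$ over $T\times\cF$. After shrinking again, it carries $T\times\{mg_i\}$ to the translate by $g_i$ of the tautological trivialization.

\emph{Step 2: bounding Taylor coefficients.} Let $f\in H^0(S_K^*,\omega^n)$. Enlarge the base to a finite extension $k/\breve\Q_p$ over which $f$, $D$, its base points and their germs are defined. Every point $(t,y)$ of $Z=T\times_{\Fl}\ov S_\infty$ in the interior comes with frames at the points $yg_i$. Through the formal period maps, $f$ then gives formal pluricanonical forms at the base points of $D$. Denote this collection by $\widehat f(t,y)$; thus $\widehat f(t_0,x)=\widehat\theta^*f$.

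Each Taylor coefficient of $\widehat f$ is a function on all of $Z$. Indeed, it is obtained from the Hecke translate of $f$ by $g_i$, by repeatedly applying the connection and the inverse of the Kodaira--Spencer map. These operations preserve canonical extensions, and our trivialization extends over the boundary by Remark~\ref{rem:HT}(3).

Suppose that $(t,y)\in Z(C)$ lies over the basic locus. Then $\mathcal N_t$ is the basic local Shimura variety. Theorem~\ref{thm:basic} gives a map $D_C\to\mathcal N_t\to\Sh_{K,C}$ whose germs at the base points are the inverses of the formal period maps. So $\widehat f(t,y)$ is the expansion of a pluricanonical form on $D_C$, namely the pullback of $f$. This pullback is an isometry for the Hodge--Tate metrics. The metric induced by $T\times D\to\mathcal N$ is continuous, and $T\times D$ is quasi-compact. So the form is bounded on $D_C$ independently of $(t,y)$.

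Let $\lambda$ be any $k$-linear combination of finitely many Taylor coefficients, and let $\|\lambda\|$ be its norm as a functional on the Banach space $H^0(D,\omega^n)$. Proposition~\ref{prop:max}, applied to $\lambda(\widehat f)$, now gives
\[
|\lambda(\widehat\theta^*f)|\leqslant c\,\|\lambda\|,
\]
with $c$ independent of $\lambda$.

\emph{Step 3: convergence.} By duality in finite dimensions, there is a ball in $H^0(D,\omega^n)$ with the following property. For every $N$, the set $A_N$ of its elements that agree with $\widehat\theta^*f$ to order $N$ at all base points is non-empty. Let $D_0$ be relatively compact in $D$. Restriction to $D_0$ is completely continuous. So, modulo any ball, the images of the $A_N$ in $H^0(D_0,\omega^n)$ form a decreasing sequence of cosets of $\mathcal O_k$-modules of finite length. These sequences stabilize. Passing to the limit, we obtain a form on $D_0$ with expansion $\widehat\theta^*f$.

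The partially proper space $\cM_{b,K_p}$ is exhausted by such $D_0$, and we can arrange that every component of $D_0$ contains a base point. So $\widehat\theta^*f$ is the expansion of a unique form $f^\sharp$ on $\cM_{b,K_p}$. The map $f\mapsto f^\sharp$ is a homomorphism of graded rings.

\emph{Step 4: the boundary.} Let $\cM^\circ_{K_p}$ be the locus where $f^\sharp\ne0$ for some $f$ of positive weight that vanishes on the boundary of $S_K^*$. It is Zariski open and contains the base points. On it, the homomorphism defines a map $\theta$ to $\Sh_K$ with the required germs. Taking norms of forms shows that these loci are compatible with changes in $K_p$. Hence $\theta^*\Et_{K,p}$ is the restriction of the local system on $\cM_{b,K_p}$. In particular, $|f^\sharp|=|f|\circ\theta$ on $\cM^\circ_{K_p}$ for the Hodge--Tate metrics.

Let $f_0,\dots,f_r$ generate $\omega^n$. Then $\max|f_i^\sharp|$ is bounded away from zero on $\cM^\circ_{K_p}$, and so everywhere by continuity. Thus $\theta$ extends to a map $\cM_{b,K_p}\to S_K^*$. Suppose that it meets the boundary. Then it does so at the center of a disc whose other points lie in $\cM^\circ_{K_p}$. This disc lifts to $\ov S_K$. By Remark~\ref{rem:HT}(1), $\theta^*\Et_{K,p}$ has non-trivial monodromy around the center. This is impossible, since it extends over the disc.
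\end{proof}

\subsection{Isogenies}

\begin{definition}[Isogenies]\label{def:isog}
For potentially crystalline points $x$ and $x'$, let $\Isog(x,x')$ be the set of pairs $(j,g)$, with $j\colon b_x\simeq b_{x'}$ and $g\in G(\A_f^p)$, such that $\theta_{x'}\circ j=\theta_x\cdot g^{-1}$. By uniqueness, this is equivalent to the single equation $\theta_{x'}(jm_x)=xg^{-1}$. These sets form a groupoid, and we write $\Gamma_x=\Isog(x,x)$.
\end{definition}

\begin{remark}[Formal properties]\label{rem:isog}
\leavevmode
\begin{enumerate}
\item The points isogenous to $x$ are the points $\theta_x(m)g$, with $m\in\cM_{b_x}(L)$ and $g\in G(\A_f^p)$.
\item By Lemma~\ref{lem:rigid}, the maps $\theta_x$ commute with maps of Shimura data, and so isogenies are functorial. For an injective map of data, a pair $(j,g)$ is an isogeny if and only if its image is one.
\item For $\sigma\in W_{E_v}$, we have $\sigma\theta_x\sigma^{-1}=\theta_{\sigma x}$. In particular, all the points $\theta_x(m)$ have the same germs $\rho_\ell$ for $\ell\ne p$, and so being good is invariant under isogeny.
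\end{enumerate}
\end{remark}

\begin{lemma}\label{lem:discrete}
The group $\Gamma_x$ is discrete in $J_{b_x}(\Q_p)\times G(\A_f^p)$.
\end{lemma}
\begin{proof}
At level $K$, the \'etale map $\theta_x$ is injective near $m_x$. Suppose that $(j,g)\in\Gamma_x$, with $g\in K^p$ and $j$ close to $1$. Then $jm_x=m_xg_p$ for some $g_p\in K_p$, and $(g_p,g)\in K$ fixes $x$. Since $K$ acts freely on $\Sh$, we have $(g_p,g)=1$. So $j$ fixes $m_x$, and $j=1$.
\end{proof}

\begin{lemma}[Fixed points are special]\label{lem:fixed}
\leavevmode
\begin{enumerate}
\item Let $(j,g)\in\Gamma_x$. Suppose that some $g_\ell$ is strongly regular, and that $j$ fixes a point of $\cF^a_{b_x}(L)$. Then $x$ is isogenous to a special point.
\item Let $x=[h,1]$, where $h$ factors through a maximal $\Q$-torus $T$, and let $\lambda\in X_*(T)$ be admissible. Then there are an embedding $\iota\colon T\to G$ over $\Q$, geometrically conjugate to the inclusion, and a special point isogenous to $x$ whose Hodge filtration is split by $\iota\circ\lambda$ and whose torus is $\iota(T)$.
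\end{enumerate}
\end{lemma}
\begin{proof}
Lift the fixed point to $m\in\cM_{b_x}(L)$, so that $jm=mg_p$ for some $g_p$. Then $(g_p,g)$ fixes $x'=\theta_x(m)$. Embed $L$ in $\mathbb C$ over $\ov\Q$, and write $x'=[h',g']$. We find that $\gamma_0=g'(g_p,g)g'^{-1}$ lies in $G(\Q)$ and fixes $h'$. As $\gamma_0$ is strongly regular, $h'$ factors through a $\Q$-torus. This proves (1).

For (2), apply this to a strongly regular $\gamma\in T(\Q)\subset\Gamma_x$, and to the point given by Lemma~\ref{lem:adm}. The elements $\gamma$ and $\gamma_0$ are geometrically conjugate, and this defines $\iota$. The action of $\iota(T)$ on $b_{x'}=b_x$ agrees with that of $T$, since $\gamma_0$ acts as $\gamma$ does. A filtration is split by at most one cocharacter of a given torus, so the cocharacter attached to $x'$ is $\iota\circ\lambda$.
\end{proof}

\section{Isogenies between special points}

\subsection{Motives}

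The next statement collects the results of~\cite[\S4]{LR} and~\cite{Mi94,Mi99,Mi02}, which are unconditional by~\cite{OAI}; see~\cite[\S3]{Mi26}.

\begin{theorem}\label{thm:milne}
\leavevmode
\begin{enumerate}
\item The category $\Mot$ is Tannakian over $\Q$, and contains the isogeny category of abelian varieties over $\F$ as a full subcategory. Its band is the protorus $P$ whose characters are the Weil numbers modulo roots of unity.
\item Reduction defines an exact tensor functor from CM motives over $\ov\Q$ to $\Mot$, compatible with the \'etale, crystalline and archimedean realizations.
\item These data are those of the pseudomotivic gerbe of Langlands--Rapoport. In particular, $G$-motives correspond to morphisms $\phi$ from this gerbe to $G$, and special $G$-motives to the morphisms attached to special points.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:mot}
Each realization identifies the scheme $\underline{\Isom}(M,M')$ with the scheme of those isomorphisms of realizations that commute with $P$. We write $\Isom(M,M')$ for its set of $\Q$-points. In particular, $I_M$ is an inner form of the centralizer of $P$ in $G$. Any positive power of a Frobenius element generates a Zariski dense subgroup of the image of $P$. A homomorphism from $P$ to a $\Q$-torus is determined by its Newton cocharacter.

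If $M$ is of type $X$, then the automorphism group of $\omega_\infty M$ is the inner form of $G_\R$ that is compact modulo its center. So $I_M(\R)$ is compact modulo $Z(G)(\R)$, and $I_M(\Q)$ is discrete and cocompact in $I_M(\A_f)$.

We will twice use the following fact. In a connected reductive real group that is compact modulo its center, two homomorphisms from a torus that are conjugate over $\mathbb C$ are conjugate over $\R$.
\end{remark}

Let $x$ be special. By the reciprocity law, $\rho_x$ is the germ of the Galois representation of the CM motive of $x$. So $x$ is good, and $b_{M_x}=b_x$. If $x'$ is also special, then the realizations and the trivializations $\eta_x,\eta_{x'}$ embed $\Isom(M_x,M_{x'})$ in $\Isom(b_x,b_{x'})\times G(\A_f^p)$. The goal of this section is:

\begin{theorem}\label{thm:cm}
For all special points $x$ and $x'$, we have $\Isog(x,x')=\Isom(M_x,M_{x'})$.
\end{theorem}

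\begin{remark}\label{rem:sub}
The theorem passes from a Shimura datum to its subdata. For isogenies, this is Remark~\ref{rem:isog}(2). An isomorphism of motives respects a reduction of structure group as soon as one of its realizations does. In particular, it suffices to prove the equality for $x_F$ and $x'_F$, for some $F$ that may depend on the two points.
\end{remark}

\begin{lemma}\label{lem:siegel}
Theorem~\ref{thm:cm} holds for every subdatum of the product of a Siegel datum with a toral datum.
\end{lemma}
\begin{proof}
For a torus $T$, both sides are translates of $T(\Q)$ by the same adelic element. For a Siegel datum, $\theta_x$ is by uniqueness the map of~\cite[Chapter 6]{RZ}, through the identification in~\cite[Lecture 24]{SW}. So both sides consist of the quasi-isogenies between the reduced abelian varieties that respect the polarizations up to a scalar. Now use Remark~\ref{rem:sub}.
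\end{proof}

\subsection{Subdata of type \texorpdfstring{$A_1$}{A1}}

\begin{setup}
Let $T\subset G$ be a maximal $\Q$-torus through which a point of $X$ factors. It splits over a CM field. We take $F$ so large that $T$ splits over a quadratic CM extension $N/F$. Complex conjugation acts by $-1$ on the roots. So each root $\alpha$ defines a simply connected $F$-group $G_\alpha\to G\otimes F$ of type $A_1$. The same is true for the image of any embedding $T\otimes F\to G\otimes F$ that is geometrically conjugate to the inclusion.
\end{setup}

\begin{lemma}\label{lem:A1}
Suppose that $h\in X_F$ factors through such a torus, and that $\alpha\circ h$ is non-trivial at some real place. Then $[h,1]$ is the image of a special point under a map $(H,Y)\to(G_F,X_F)$, where $(H,Y)$ is as in Lemma~\ref{lem:siegel}, $H^{\mathrm{der}}=\Res_{F/\Q}G_\alpha$, and $H$ is a central extension of the subgroup generated by $H^{\mathrm{der}}$ and the torus.
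\end{lemma}
\begin{proof}
Let $H_0\subset G_F$ be this subgroup. Together with $h$, it defines a Shimura datum of type $A_1$. By~\cite[2.3.10]{De79}, there is a datum $(H_1,Y_1)$ of Hodge type with the same adjoint datum and with $H_1^{\mathrm{der}}$ simply connected. After conjugating by $H_0^{\mathrm{ad}}(\Q)$, we may assume that some $h_1\in Y_1$ has the same adjoint image as $h$. Take $H=(H_0\times_{H_0^{\mathrm{ad}}}H_1)^\circ$, with the special point given by $(h,h_1)$. Its derived group maps isomorphically to $H_1^{\mathrm{der}}$, so $H$ embeds in $H_1\times H^{\mathrm{ab}}$.
\end{proof}

\begin{lemma}\label{lem:flags}
Let $I$ be a connected reductive $F$-group that is compact modulo its center at all real places. Let $T\subset I$ be a maximal torus split by $N$, with associated rank one groups $I_\alpha$. Let $B\supset T$ and $B'$ be Borel subgroups of $I\otimes N$. After enlarging $F$, there is an element of the group generated by the $I_\alpha(F)$ that conjugates $B$ to $B'$.
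\end{lemma}
\begin{proof}
We use induction on the length of a minimal gallery from $B$ to $B'$. Let $B_1$ be its second term. Then $B$ and $B_1$ are two $N$-points on the projective line attached to a simple root $\alpha$. The group $I_\alpha$ is the special unitary group of a totally definite Hermitian plane over $N$. After adjoining to $F$ the square root of a totally positive element, the two lines in this plane have generators of the same length. So some $k\in I_\alpha(F)$ conjugates $B$ to $B_1$. Now replace $B'$ with $k^{-1}B'k$.
\end{proof}

The next lemma is a form of the exchange property for Coxeter matroids. Consider tuples $(\lambda_1,\dots,\lambda_n)$ of minuscule or central coweights. An \textbf{exchange} replaces two entries with $\langle\alpha,\lambda_i\rangle=-1$ and $\langle\alpha,\lambda_j\rangle=1$, for a root $\alpha$, by their reflections $\lambda_i+\alpha^\vee$ and $\lambda_j-\alpha^\vee$.

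\begin{lemma}\label{lem:exchange}
Suppose that $\lambda_i$ and $\lambda_i'$ are Weyl conjugate for all $i$, and that $\sum\lambda_i=\sum\lambda_i'$. Then the two tuples are connected by a sequence of exchanges.
\end{lemma}
\begin{proof}
Set $e_i=\lambda_i'-\lambda_i$, and fix a Weyl-invariant Euclidean norm. Suppose that $e_i\ne0$. Distinct Weyl conjugates do not lie in a common closed chamber. So there is a root $\alpha$ with $\langle\alpha,\lambda_i\rangle=-1$ and $\langle\alpha,\lambda_i'\rangle=1$. Since $\sum e_j=0$, we have $\langle\alpha,e_j\rangle\leqslant-1$ for some $j$. Then $\langle\alpha,\lambda_j\rangle=1$ or $\langle\alpha,\lambda_j'\rangle=-1$. Accordingly, an exchange in the first or the second tuple replaces $(e_i,e_j)$ with $(e_i-\alpha^\vee,e_j+\alpha^\vee)$. This changes $\sum|e_k|^2$ by $|\alpha^\vee|^2\langle\alpha,e_j\rangle<0$. Exchanges are reversible, so we conclude by induction.
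\end{proof}

\subsection{The comparison}

\begin{lemma}\label{lem:frob}
An isogeny $\delta$ between special points $x$ and $x'$ commutes with the actions of $P$.
\end{lemma}
\begin{proof}
Let $\pi_x\in\Gamma_x$ be the $p^r$-Frobenius element of $M_x$, for $r$ sufficiently divisible; it is a rational point of the torus of $x$. It is the product of $(r\nu_{b_x})(p)$, which is central in $J_{b_x}(\Q_p)$, with an element of a compact subgroup. The same holds for $\pi_{x'}$, and $\delta$ respects Newton cocharacters. So the elements $\delta\pi_x^{n!}\delta^{-1}\pi_{x'}^{-n!}$ of $\Gamma_{x'}$ tend to $1$. By Lemma~\ref{lem:discrete}, they are eventually trivial.
\end{proof}

\begin{proposition}\label{prop:aut}
For a special point $x$, we have $\Gamma_x=I_{M_x}(\Q)$.
\end{proposition}
\begin{proof}
We may assume that $x=[h,1]$, with maximal torus $T$. Write $I=I_{M_x}$; then $T$ is also a maximal torus of $I$. We make two observations, which hold for all large $F$.

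First, $\Gamma_{x_F}\cap T_F(\A_f)=T_F(\Q)$. Indeed, an element $t\in T_F(\A_f)$ satisfies $t_pm_{x_F}=m_{x_F}t_p$. So it is an isogeny exactly when $x_Ft=x_F$.

Second, $\Gamma_{x_F}$ contains the image of $I_\alpha(F)$ for every root $\alpha$ of $I$. If $\alpha\circ h$ is trivial at all real places, then $I_\alpha=G_\alpha$ fixes $h$, and this is clear. Otherwise, take $(H,Y)$ from Lemma~\ref{lem:A1}. The automorphism group of the motive of its special point has derived group $\Res_{F/\Q}I_\alpha$. So the claim follows from Lemma~\ref{lem:siegel} and functoriality.

Now let $\delta\in I(\A_f)$ be such that conjugation by $\delta$ is induced by an automorphism of $I$ over $\Q$. By Lemma~\ref{lem:flags}, for large $F$ there is a $k\in\Gamma_{x_F}\cap I_F(\Q)$ such that $k^{-1}\delta$ normalizes a Borel subgroup $B\supset T$ of $I\otimes N$. It then normalizes the complex conjugate of $B$ as well, and so lies in $T_F(\A_f)$. By the first observation, $\delta\in\Gamma_{x_F}$ if and only if $\delta\in I_F(\Q)$. Equivalently, $\delta\in\Gamma_x$ if and only if $\delta\in I(\Q)$.

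This shows that $I(\Q)\subset\Gamma_x$. By Lemmas~\ref{lem:discrete} and~\ref{lem:frob}, $\Gamma_x$ is a discrete subgroup of $I(\A_f)$. So it contains the cocompact subgroup $I(\Q)$ with finite index. Every $\delta\in\Gamma_x$ therefore normalizes a subgroup of finite index in $I(\Q)$. Such a subgroup is Zariski dense, so the previous paragraph applies to $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cm}]
We may assume that one of the two sets is non-empty. Call two special points \emph{linked} if the two sets attached to them have an element in common. This is an equivalence relation. It is preserved by maps of data, and Hecke translates are linked. By Proposition~\ref{prop:aut}, the theorem holds for linked points. So it suffices to link $x_F$ with $x'_F$ for some $F$.

Let $T$ and $T'$ be maximal tori for $x$ and $x'$. By Remark~\ref{rem:mot} or Lemma~\ref{lem:frob}, the two maps $P\to G$ are geometrically conjugate. So conjugation by some element of $G(\ov\Q)$ gives an isomorphism $\iota'\colon T\to T'$ that is compatible with the maps from $P$. Choose $F$ and $N$ such that $N$ splits both tori, and such that all places of $F$ above $p$ split in $N$. The map $\iota'$ commutes with complex conjugation, which acts by $-1$ on the coroots. So it is defined over $F$.

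Let $\lambda$ and $\iota'\circ\lambda'$, with $\lambda,\lambda'\in X_*(T_F)$, be the cocharacters that split the Hodge filtrations at $x_F$ and $x'_F$. They have the same $p$-adic Galois average, namely the Newton cocharacter of $P\to T_F$. Choose one place $w$ of $N$ above each $p$-adic place of $F$. The embeddings $\tau\colon N\to\ov\Q$ that induce these places form a CM type. We can thus write $\lambda=(\lambda_\tau)$ and $\lambda'=(\lambda'_\tau)$, with entries in $X_*(T\otimes N)$. Here $\lambda_\tau$ and $\lambda'_\tau$ are Weyl conjugate, and the equality of averages says that
\[
\sum_{\tau\mapsto w}\lambda_\tau=\sum_{\tau\mapsto w}\lambda'_\tau\qquad\text{for each }w.
\]
By Lemma~\ref{lem:exchange}, we can pass from $\lambda$ to $\lambda'$ by exchanges, each of which involves two embeddings above the same $w$.

Each such exchange is realized by a linked point. Indeed, let $\alpha$ be its root, and lift the current special point to $(H,Y)$ by Lemma~\ref{lem:A1}. Add $\alpha^\vee_\tau-\alpha^\vee_{\tau'}$ to the cocharacter of the lift. The result is Weyl conjugate in $H$ to the original. It has the same Galois average, because $\alpha_\tau^\vee$ and $\alpha_{\tau'}^\vee$ are conjugate under $\Gal(\ov\Q_p/\Q_p)$. So it is admissible. Lemma~\ref{lem:fixed}(2) gives an isogenous special point of $(H,Y)$ with this cocharacter, and by Lemma~\ref{lem:siegel} the two points are linked.

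We have thus linked $x_F$ to a special point $x''$ with cocharacter $\iota''\circ\lambda'$, where $\iota''\colon T_F\to G_F$ is geometrically conjugate to the inclusion. The elements of $G_F$ that conjugate $\iota''$ to $\iota'$ form a $T_F$-torsor. It has a real point: we can first conjugate the two points of $X_F$ into each other, and then apply the last fact in Remark~\ref{rem:mot} to their centralizer. By Remark~\ref{rem:MB}, it has a rational point after enlarging $F$. Then $x''$ is a Hecke translate of $x'_F$.
\end{proof}

\section{Special points in isogeny classes}

In this section we show that every good point becomes isogenous to a special point after Weil restriction.

\subsection{A finiteness statement}

\begin{lemma}\label{lem:finite}
Suppose that $K=K_pK_\ell K^{p,\ell}$, with $K_\ell$ a pro-$\ell$ group. Fix a finite extension $k/E_v$, a quasi-compact open subspace $\Delta\subset\cM_{b,K_p}$, and a compact open subgroup $J_0\subset J_b(\Q_p)$. Let $\Sigma\subset\Sh_K(k)$ be the set of good points at which $\Et_{K,p}$ is crystalline over $k$. Then the uniformizations $\theta$ for which $\theta(\Delta(L))$ meets $\Sigma$ lie in finitely many orbits under $J_0\times K^p$.
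\end{lemma}
\begin{proof}
We first show that $\Sigma$ does not accumulate at a boundary point of $\ov S_K(k)$. After a finite extension, such a point has a polydisc neighborhood in which the boundary is given by $q_1\cdots q_s=0$. By Abhyankar's lemma, the pro-$\ell$ fundamental group of its complement over $\breve k$ is $\Z_\ell(1)^{s+1}$, corresponding to the roots of a uniformizer and of the $q_i$. So inertia at a $k$-point $y$ acts on $\Et_{K,\ell}$ through $u_0\prod u_i^{v(q_i(y))}$, for fixed commuting elements $u_i$. By Remark~\ref{rem:HT}(1), this has finite order for at most one vector of exponents. But the exponents tend to infinity as $y$ approaches the boundary point.

The closure of $\Sigma$ in $\Sh_K(k)$ is therefore compact. A limit of crystalline representations with bounded Hodge--Tate weights is crystalline~\cite{Liu}, so Theorem~\ref{thm:unif} applies at each of its points. Since uniformizations are \'etale, $\Sigma$ is covered by finitely many sets $\theta_i(\Delta_i(L))$, with $\Delta_i\subset\cM_{b_i,K_p}$ quasi-compact.

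Suppose that $\theta(\Delta(L))$ meets $\theta_i(\Delta_i(L))$. Then $\theta(m)=\theta_i(m')g$ for some $g\in K^p$, and for points $m$ and $m'$ of the preimages $\widetilde\Delta$ and $\widetilde\Delta_i$ at infinite level. Since $\rho_m=\rho_{m'}$, there is an isomorphism $j\colon b\simeq b_i$ with $jm=m'$. By uniqueness, $\theta=(\theta_i\circ j)\cdot g$. On the quasi-compact space $\widetilde\Delta\times_{\Fl}\widetilde\Delta_i$, the two trivializations of $\cE_\infty$ differ by a map to $G$. This map is bounded, and its value at $(m,m')$ is $j$. So $j$ lies in one of finitely many cosets of $J_0$.
\end{proof}

\subsection{Construction of a regular self-isogeny}

\begin{theorem}\label{thm:lift}
Let $x$ be a good point. For a suitable $F$, the point $x_F$ is isogenous to a special point.
\end{theorem}
\begin{proof}
Since $\theta_x$ is \'etale, we may replace $x$ by an isogenous point of $\Sh(\ov\Q_p)$. Then $\rho_x$ extends to an open subgroup of $\Gal(\ov\Q_p/\Q_p)$. Fix $\ell\ne p$. The image of $\rho_{x,\ell}$ is virtually solvable. After replacing $G$ by some $G_F$, we may assume that an open subgroup of this image lies in a Borel subgroup $B\subset G_{\Q_\ell}$.

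Choose $K$ such that $K_\ell$ is pro-$\ell$ and has an Iwahori decomposition with respect to $B$ and a maximal torus of $B$. Choose $k$ such that $x$ maps to $\Sh_K(k)$, such that $\rho_{x,p}$ is crystalline over $k$, and such that $\rho_{x,\ell}(\Gal(\ov k/k))\subset B$. Write $b=b_x$, $J=J_b(\Q_p)$ and $\theta=\theta_x$. The isocrystal $b$ descends to the residue field of $k$; let $\phi\in J$ be its linear Frobenius. This gives a descent datum to $k$ on $\cM_{b,K_p}$, for which $m_x$ is rational. By uniqueness, $\theta$ is defined over $k$ at level $K$. A Frobenius element $\sigma$ acts on $J$ by $\sigma(j)=\phi^{-1}j\phi$.

Let $\Delta\subset\cM_{b,K_p}$ be a small closed ball over $k$ around $m_x$, identified with the unit polydisc. Let $J_0\subset J$ be a compact open subgroup that preserves $\Delta$ and acts trivially on it modulo $p$.

\emph{Step 1: an element that is regular at $\ell$.} Let $t$ be an element of the chosen torus such that conjugation by $t^{-1}$ strictly contracts the unipotent radical of $B$. For $n\geqslant0$, the representation $t^{-n}\rho_{x,\ell}t^n$ takes values in $K_\ell$, so that $xt^n$ maps to $\Sigma$. By Lemma~\ref{lem:finite}, two of the uniformizations $\theta t^n$ lie in the same orbit. This gives $\gamma=(j,g)\in\Gamma_x$ such that $g_\ell$ is conjugate to an element of $K_\ell t^a$, with $a>0$.

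By the Iwahori decomposition, $(K_\ell t^aK_\ell)^n=K_\ell t^{an}K_\ell$. So, in every representation, the eigenvalues of $g_\ell$ have the same valuations as those of $t^a$. The cocharacter defined by these valuations is regular, and the centralizer of $g_\ell$ centralizes it. Hence $g_\ell$ is strongly regular.

\emph{Step 2: this element is semisimple at $p$.} By Remark~\ref{rem:isog}(3), the Weil group of $k$ acts on $\Gamma_x$, through its action on $J$ and through conjugation by $\rho_x$ on $G(\A_f^p)$. This action is continuous for the profinite topology, and $\Gamma_x$ is discrete. So, after an unramified extension of $k$, the element $j$ commutes with $\phi$. After another one, the unipotent part $\phi_u$ lies in $J_0$.

The commuting unipotent elements $\phi_u$ and $j_u$ lie in the unipotent radical of a parabolic $\Q_p$-subgroup of the connected centralizer of $\phi_s$ and $j_s$. So there are elements $z_n\in J$ that commute with $\phi_s$ and $j_s$, and satisfy $z_n^{-1}\phi_uz_n\to1$ and $z_n^{-1}j_uz_n\to1$. The elements $c_n=z_n^{-1}\sigma(z_n)=z_n^{-1}\phi_u^{-1}z_n\phi_u$ tend to $\phi_u$, and so eventually lie in $J_0$.

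The equation $m=c_n\sigma(m)$ then has a solution in $\Delta(\breve k)$. Indeed, $c_n$ is the identity modulo $p$, and so each step of a successive approximation is an Artin--Schreier equation over $\F$. For this solution, $\theta(z_nm)$ lies in $\Sigma$. By Lemma~\ref{lem:finite}, we may pass to a subsequence along which all $\theta\circ z_n$ lie in one orbit under $J_0\times K^p$.

The element $\gamma_n=(z_n^{-1}jz_n,g)$ stabilizes $\theta\circ z_n$. So the $\gamma_n$ are conjugate, under the compact group $J_0\times K^p$, to elements of a single discrete group. As they converge to $(j_s,g)$, they fall into finitely many conjugacy classes under this compact group. These classes are closed, so $j_s$ is conjugate to $j$. That is, $j$ is semisimple.

\emph{Step 3: a fixed point.} Choose a maximal torus of $J_b$ that contains $j$. By Lemmas~\ref{lem:admF} and~\ref{lem:adm}, $j$ fixes an $L$-point of the period domain of $G_F$ for some $F$. The element $g_\ell$ remains strongly regular in $G_F$, so Lemma~\ref{lem:fixed}(1) applies.
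\end{proof}

\section{The main theorem and its applications}

\subsection{Proof of Theorem~\ref{A}}\label{sub:main}

\begin{construction}[Points isogenous to special points]\label{con:special}
For a special point $y$, consider the assignment
\[
\theta_y(m)g\longmapsto(M_y,\eta_yg,m).
\]
We have $\theta_y(m)g=\theta_{y'}(m')g'$ exactly when there is a $j$ with $jm=m'$ and $(j,g'g^{-1})\in\Isog(y,y')$. By Theorem~\ref{thm:cm}, this is the condition for the two triples to be isomorphic. So we obtain a bijection from the points isogenous to special points onto the motivic points with special $M$. It is functorial and $G(\A_f)$-equivariant.

It is also $W_{E_v}$-equivariant. By Remark~\ref{rem:isog}(3), it is enough to check this at special points. There we need to know that, for $\sigma\in\Gal(\ov\Q/E)$, the CM motive of $\sigma y$, with its $G$-structure and level structure, is the $\sigma$-conjugate of that of $y$. This is the theorem of Borovoi and Milne on conjugates of Shimura varieties~\cite[II.4.2, II.5.5]{Mi90}, combined with the motivic description of the Taniyama group~\cite{De82}.
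\end{construction}

\begin{construction}[Descent]
Let $x$ be any good point. By Theorem~\ref{thm:lift}, Construction~\ref{con:special} applies to $x_F$ for some $F$, which we may take to be Galois over $\Q$. Let $(M',\eta',m')$ be the resulting motivic point of $(G_F,X_F)$.

The group $\Gal(F/\Q)$ acts on the datum $(G_F,X_F)$ and fixes $x_F$. By functoriality, it fixes this motivic point. Triples have no non-trivial automorphisms, so we obtain an action on $M'$ that is compatible with $\eta'$ and $m'$. Now $M'$ induces an $F$-linear tensor functor $\mathrm{Rep}_F(G)\to\Mot\otimes F$, and the action is a descent datum on this functor. It descends to a $G$-motive $M_x$.

The trivialization $\eta'$ and the isomorphism $b_{M'}\simeq b_{x_F}$ are invariant. They therefore descend to a trivialization $\eta_x$ and an isomorphism $b_{M_x}\simeq b_x$. The $G_F$-motive induced by $M_x$ is $M'$, as one checks on the \'etale realization. Projecting to a real place of $F$ shows that $M_x$ is of type $X$. So $(M_x,\eta_x,m_x)$ is a motivic point of $(G,X)$.
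\end{construction}

The motivic points of $G$ inject into those of $G_F$, for the reason given in Remark~\ref{rem:sub}. So the map $x\mapsto(M_x,\eta_x,m_x)$ does not depend on $F$. It inherits injectivity, functoriality and equivariance from Construction~\ref{con:special}. It carries $\theta_x(m)g$ to $(M_x,\eta_xg,m)$. This proves all assertions of Theorem~\ref{A} other than (1)--(3). For these, we need:

\begin{lemma}\label{lem:potspecial}
Let $(M,\eta,m)$ be a motivic point. For a suitable $F$, the induced $G_F$-motive $M_F$ is special.
\end{lemma}
\begin{proof}
Choose a maximal torus $T\subset I_M$. It contains the image of $P$, and $T_{\Q_p}$ is a maximal torus of $J_{b_M}$. By Lemma~\ref{lem:admF}, there is an admissible cocharacter $\lambda=(\lambda_\tau)$ of $T_F$ for some $F$.

The motive $M$ determines a Galois-stable geometric conjugacy class of embeddings $T\to G$. This is a homogeneous variety $V$ under $G$. Fix a connected component $X^+\subset X$. For each real place $\tau$ of $F$, consider the embeddings in $V(\R)$ that carry $\lambda_\tau$ to the cocharacter of a point of $X^+$. They form an open set. It is non-empty: $T_\R$ is compact modulo the center, so it transfers to a maximal torus through which a point of $X^+$ factors, and the whole Weyl group of that torus acts on it by real automorphisms.

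By Remark~\ref{rem:MB}, after enlarging $F$, we obtain an embedding $T_F\to G_F$ and a special point $y$ with cocharacter $\lambda$. The two maps $P\to T_F$ given by $M$ and by $M_y$ have the same Newton cocharacter, and hence coincide. So $\underline{\Isom}(M_F,M_y)$ is a torsor under $(I_M)_F$. Both motives are of type $X_F$, so this torsor has a real point by Remark~\ref{rem:mot}. By Remark~\ref{rem:MB}, it has a rational point after enlarging $F$ once more.
\end{proof}

\begin{proof}[Proof of assertions \emph{(1)--(3)}]
Let $(M,\eta,m)$ be a motivic point. By Lemma~\ref{lem:potspecial}, for some Galois $F$, its image corresponds to a point $z\in\Sh(G_F)(L)$. By injectivity, $z$ is fixed by $\Gal(F/\Q)$. Embed $L$ in $\mathbb C$ over $\ov\Q$, and write $z=[h,g]$. For each $s\in\Gal(F/\Q)$, there is a unique $c_s\in G_F(\Q)$ with $(h,g)=c_s\cdot s(h,g)$.

The $c_s$ form a cocycle with values in $G(F)$; let $\beta\in H^1(\Q,G)$ be its class. It is trivial at all finite places, because $c_s=g\,s(g)^{-1}$. It is trivial at infinity, because $F$ is totally real. Thus $\beta\in\ker^1(\Q,G)$.

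Suppose that $\beta=1$, so that $c_s=a\,s(a)^{-1}$ for some $a\in G(F)$. The $c_s$ have trivial image in $A$, so $a\in G_F(\Q)$. The pair $a^{-1}(h,g)$ is invariant, and so lies in $X\times G(\A_f)$. Hence $z=x_F$ for a point $x\in\Sh(L)$. This point is good, and its motivic point is the given one. This proves (1).

In (2), the condition is necessary by functoriality. If it holds, then the image of $z$ in $\Sh((G^{\mathrm{ab}})_F)$ comes from $\Sh(G^{\mathrm{ab}})$, by injectivity. So $\beta$ has trivial image in $\ker^1(\Q,G^{\mathrm{ab}})$. Since $G^{\mathrm{der}}$ is simply connected, this implies $\beta=1$~\cite[\S4]{Kot}.

For (3), let $x$ be good, and let $T\subset I_{M_x}$ be a maximal torus. By injectivity, $\Gamma_x=I_{M_x}(\Q)$. When $G_{\Q_p}$ is quasi-split, every maximal torus of $J_{b_x}$ has an admissible cocharacter~\cite[Corollary 1.1.17]{KMS}. We can therefore apply Lemmas~\ref{lem:adm} and~\ref{lem:fixed}(1) to a strongly regular element of $T(\Q)$. It follows that $x$ is isogenous to a special point, and so $M_x$ is special. The converse is contained in Construction~\ref{con:special}.
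\end{proof}

\subsection{Isogeny classes and integral canonical models}\label{sub:LR}

\begin{proof}[Proof of Theorem~\ref{C}]
The equality $\Gamma_x=I_{M_x}(\Q)$ and the last assertion were just proved. The description of $I_{M_x}$ is in Remark~\ref{rem:mot}.
\end{proof}

\begin{remark}[Specialization]\label{rem:sp}
Suppose that $K_p=\mathcal G(\Z_p)$ is hyperspecial. Let $X_p(b)$ be the set of $(\mathcal G,\mu)$-apertures over $\F$ equipped with an isomorphism of their isocrystal with $b$. This is the affine Deligne--Lusztig set of $(b,\mu)$; see~\cite[\S3.3]{MY}. By~\cite[\S5.1]{MY}, crystalline $K_p$-local systems of type $\mu$ over a finite extension of $\breve\Q_p$ correspond to apertures over its ring of integers. Passing to the special fiber gives a surjection
\[
\mathrm{sp}\colon\cM_{b,K_p}(L)\to X_p(b),
\]
which is compatible with $J_b(\Q_p)$ and with the Weil group. The fiber over $\Lambda$ is the set of $L$-points of an open polydisc $D_\Lambda\subset\cM_{b,K_p}$. This polydisc is identified, together with its local system, with the generic fiber of the universal deformation space of $\Lambda$. See~\cite[\S8.7]{MY}, where this is deduced from a theorem of Ito.
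\end{remark}

\begin{proof}[Proof of Theorem~\ref{B}]
By the pointwise criterion for an ICM and by limpidity, $\Ss_{K_p}(\mathcal O_L)$ is the set of good points modulo $K_p$. The models are smooth, and their transition maps are finite \'etale~\cite[\S6.5]{MY}. So this set surjects onto $\Ss_{K_p}(\F)$.

Let $x$ be such a point, with reduction $\ov x$, and set $\Lambda=\mathrm{sp}(m_x)$. Then $\Lambda$ is the syntomic realization at $\ov x$. The Serre--Tate property identifies $D_\Lambda$ with the residue disc of $\ov x$. This identification is compatible with the local systems and carries $m_x$ to $x$. By Lemma~\ref{lem:rigid}, it is the restriction of $\theta_x$. So the bijection of Theorem~\ref{A} carries the fibers of reduction onto the fibers of $\mathrm{sp}$, and induces a bijection
\[
\Ss_{K_p}(\F)\simeq\bigsqcup_MI_M(\Q)\backslash\bigl(X_p(b_M)\times X^p(M)\bigr).
\]
Here $X^p(M)$ is the set of trivializations of $\omega^pM$. By Theorem~\ref{A}(3), $M$ runs over the special $G$-motives.

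Since $G_{\Q_p}$ is unramified, the admissible morphisms are exactly those conjugate to the morphism of a special point; see~\cite[Satz 5.3]{LR} and~\cite[\S3.3]{KSZ}. So Theorem~\ref{thm:milne}(3) identifies the right-hand side with the Langlands--Rapoport set. The compatibilities follow from those in Theorem~\ref{A}. In particular, a Frobenius element of $W_{E_v}$ replaces a motive and its lattice by their Frobenius twists, and this is the operator $\Phi$ of~\cite{LR}.
\end{proof}

\end{document}
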